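# On the Near-Optimality of Kernel Based Nonparametric Tests against Arbitrary Alternatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tests that maximize a studentized kernel discrepancy over a family of kernels are known to be minimax optimal, or nearly so, against several classes of smooth alternatives. We show that this does not depend on smoothness. Take any set of alternatives whose likelihood ratios are bounded above and below. If some test detects all of them with $n$ observations, then a maximum of studentized kernel statistics does so with $C_\varepsilon n^{1+\varepsilon}$ observations, for every $\varepsilon>0$. The constant depends neither on the set nor on the dimension, and some unbounded loss is unavoidable in the underlying covering bound. The result applies to goodness-of-fit, homogeneity and independence. It also determines the sample complexity of each problem, up to a subpolynomial factor, by a covering quantity that plays for testing the role that metric entropy plays for estimation. The main step is a new lower bound: a random signal whose quadratic forms have small enough tails cannot be detected by any test.

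## 1 Introduction

Kernel embedding is a standard way to construct nonparametric tests. A positive semidefinite kernel $K$ measures the difference between two distributions by the squared maximum mean discrepancy (MMD),
$$
\gamma_K^2(\mathbb P,\mathbb Q)=\iint K(x,y)\,d(\mathbb P-\mathbb Q)(x)\,d(\mathbb P-\mathbb Q)(y),
$$
which can be estimated by a quadratic statistic (Gretton et al., 2012). Power depends strongly on $K$, so it is common to maximize a studentized estimate over several kernels.

We consider three problems. In each, densities are taken with respect to a probability measure $\mu$ on an arbitrary measurable space, and the null hypothesis says that a function $f$, the *departure*, is zero.

**Goodness-of-fit tests.** We observe a sample with density $p$ and test whether it comes from $\mu$. The departure is $f=p-1$.

**Homogeneity tests.** We observe independent samples with densities $p$ and $q$. The departure is $f=p-q$.

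**Independence tests.** We observe a sample of $k$-tuples with joint density $p$ and marginals $p_1,\dots,p_k$. The departure is $f=p-p_1\otimes\cdots\otimes p_k$.

Li and Yuan (2019) proved that Gaussian kernels attain the minimax detection boundary over Sobolev balls in all three problems. They also showed that maximizing over the scale of the kernel adapts to unknown smoothness. Related guarantees were obtained for aggregated tests (Fromont et al., 2013; Albert et al., 2022; Schrab et al., 2023) and for regularized kernels (Hagrass et al., 2024; Hagrass and Sriperumbudur, 2026). In each case the kernels and the lower bound are tailored to a particular smoothness class.

This leaves open whether the kernel approach itself has limits. Every kernel statistic is quadratic, and one might expect that some sets of alternatives can be detected far sooner by statistics of higher order. To rule this out we need a lower bound for sets about which nothing is assumed.

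For estimation, metric entropy supplies such a general theory (Birgé, 1983; Yang and Barron, 1999). Testing rates have mostly been derived class by class (Baraud, 2002; Ingster and Suslina, 2003). The closest general results concern the Gaussian sequence model. Neykov (2023) characterized the testing rate of orthosymmetric, quadratically convex sets by Kolmogorov widths, up to constants. Jia and Polyanskiy (2025) proved a one-sided comparison with estimation for orthosymmetric convex sets, and named an entropy-type characterization of testing as a longer term goal.

We address both questions. For a finite dimensional subspace $V$ of a Hilbert space and $t\ge1$, let $\Pi_V$ be the orthogonal projection onto $V$, and put
$$
\psi(V,t)=\sqrt{t\dim V}+t .
$$
A *weighted family* is a countable collection $\mathcal V=\{(V_j,t_j)\}$ of such pairs with $\sum_je^{-t_j}\le1$. The *testing width* of a set $S$ is
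$$
w(S)=\inf_{\mathcal V}w(S;\mathcal V),\qquad w(S;\mathcal V)=\sup_{f\in S}\,\inf_j\,\frac{\psi(V_j,t_j)}{\|\Pi_{V_j}f\|^2}.
$$
It balances the dimension of the subspaces used to cover $S$ against the logarithm of their number.

Let $n^*(S)$ be the smallest sample size at which some test detects every departure in $S\subset L_2(\mu)$. Under boundedness of the densities alone, we prove that in all three problems
$$
c\,n^*(S)\le w(S)\le C_\varepsilon\,n^*(S)^{1+\varepsilon}\qquad\text{for every }\varepsilon>0, \tag{1}
$$
and that a maximum of studentized MMD statistics succeeds with $O(w(S))$ observations. The first inequality is of a familiar kind from testing by model selection (Baraud et al., 2003; Fromont et al., 2013). Our contribution is the second. It is in the spirit of the Kahn–Kalai conjecture, proved by Park and Pham (2024): the bound given by the best union of elementary events is always nearly correct.

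Sections 2, 3 and 4 treat the three problems in turn, and Section 5 treats adaptation. Section 6 states the Gaussian results on which the lower bounds rest. Section 7 discusses what remains open. Proofs are in Section 8, with two technical lemmas deferred to the appendices.

## 2 Test for Goodness-of-fit

Fix $0<b\le1\le B$ and let
$$
\mathcal F=\Big\{f:\int f\,d\mu=0,\ b\le1+f\le B\Big\}.
$$
Let $S$ be any nonempty subset of $\mathcal F$. Given $X_1,\dots,X_n\sim p$, we test $H_0^{\rm GOF}:p=1$ against $H_1^{\rm GOF}(S):p-1\in S$. The power of a test is its smallest rejection probability over the alternative. Throughout, $\alpha,\beta>0$ and $\alpha+\beta<1$, and $n^*(S)$ refers to level $\alpha$ and power $1-\beta$.

For a subspace $V$ with orthonormal basis $(\phi_l)$, let $K_V(x,y)=\sum_l\phi_l(x)\phi_l(y)$. The squared MMD for this kernel is $\|\Pi_Vf\|^2$. We studentize it by sample splitting, following Shekhar et al. (2022). Take $n=2m$, discarding one observation if necessary, and simulate $Y_1,\dots,Y_n\sim\mu$. Put
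$$
\hat g_V=\frac1m\sum_{i\le m}\big[K_V(X_i,\cdot)-K_V(Y_i,\cdot)\big],\qquad
\xi_i=\hat g_V(X_i)-\hat g_V(Y_i),\qquad
T_V=\frac{\sum_{i>m}\xi_i}{(\sum_{i>m}\xi_i^2)^{1/2}},
$$
with $0/0=0$. The test $\Phi_{\mathcal V}^{\rm GOF}$ rejects if
$$
T_{V_j}\ge\sqrt{2t_j+2\log(1/\alpha)}\quad\text{for some }j. \tag{2}
$$

**Theorem 1.** *For every weighted family $\mathcal V$ and every $n\ge 2$, the test $\Phi^{\rm GOF}_{\mathcal V}$ has level $\alpha$.*

Its power is controlled by how well $\mathcal V$ covers $S$.

**Theorem 2.** *There is a universal constant $C_0$ such that $\Phi^{\rm GOF}_{\mathcal V}$ has power at least $1-\beta$ against $H_1^{\rm GOF}(S)$ whenever*
$$
n\ge C_0B\beta^{-2}\log(e/\alpha)\,w(S;\mathcal V). \tag{3}
$$

For example, let $S$ consist of departures of norm at least $\Delta$ in a Sobolev ball of order $s$ on the $d$-dimensional torus. One space of trigonometric polynomials, of dimension $O(\Delta^{-d/s})$, captures half the norm of each of them. Hence $w(S)\lesssim\Delta^{-(4s+d)/(2s)}$, which corresponds to the boundary $n^{-2s/(4s+d)}$ of Li and Yuan (2019). If instead $S$ consists of $M$ functions of norm $\Delta$, then $M$ lines give $w(S)\lesssim\Delta^{-2}\log(eM)$.

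Our main result says that no test can do much better than (3), whatever $S$ may be.

**Theorem 3.** *For every $\varepsilon>0$ there is a constant $C=C(\varepsilon,\alpha,\beta,b,B)$ with the following property. If $S\subset\mathcal F$ and some level $\alpha$ test based on $n$ observations has power at least $1-\beta$ against $H_1^{\rm GOF}(S)$, then*
$$
w(S)\le Cn^{1+\varepsilon}.
$$

Theorems 2 and 3 give (1). In particular, if departures of size $\Delta$ in some class require $\Delta^{-a+o(1)}$ observations, then a kernel test of the form (2) attains the exponent $a$.

## 3 Test for Homogeneity

We now observe $X_1,\dots,X_n\sim p$ and $Y_1,\dots,Y_n\sim q$, and test $H_0^{\rm HOM}:p=q$ against
$$
H_1^{\rm HOM}(S):\quad p,q\le B,\quad p-q\in S.
$$
As in Schrab et al. (2023), structure is imposed on the difference only. Let $\Phi^{\rm HOM}_{\mathcal V}$ be the test (2) computed from the two samples.

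**Theorem 4.** *Let $S\subset\mathcal F$.*

*(i) The test $\Phi^{\rm HOM}_{\mathcal V}$ has level $\alpha$ for every common distribution of the two samples. Under (3), its power against $H_1^{\rm HOM}(S)$ is at least $1-\beta$.*

*(ii) If any level $\alpha$ test has power at least $1-\beta$ against $H_1^{\rm HOM}(S)$, then $w(S)\le Cn^{1+\varepsilon}$, with $C$ as in Theorem 3.*

## 4 Test for Independence

Let $\mu=\mu_1\otimes\cdots\otimes\mu_k$. Let $S\subset\mathcal F$ consist of functions whose $k$ marginals vanish, as those of any departure from independence must. We test $H_0^{\rm IND}:p=p_1\otimes\cdots\otimes p_k$ against
$$
H_1^{\rm IND}(S):\quad p\le B,\quad p_1\otimes\cdots\otimes p_k\le B,\quad p-p_1\otimes\cdots\otimes p_k\in S.
$$
Divide the sample into groups of $k+1$. From a group $X_0,\dots,X_k$, form the independent pair $X_0$ and $(X_1^1,\dots,X_k^k)$, where superscripts denote components. The second member has density $p_1\otimes\cdots\otimes p_k$. Let $\Phi_{\mathcal V}^{\rm IND}$ be the test (2) computed from these pairs.

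**Theorem 5.** *(i) The test $\Phi^{\rm IND}_{\mathcal V}$ has level $\alpha$ under every product distribution. If $\lfloor n/(k+1)\rfloor$ satisfies (3) in place of $n$, its power against $H_1^{\rm IND}(S)$ is at least $1-\beta$.*

*(ii) If any level $\alpha$ test has power at least $1-\beta$ against $H_1^{\rm IND}(S)$, then $w(S)\le Cn^{1+\varepsilon}$, with $C$ as in Theorem 3.*

## 5 Adaptation

The family $\mathcal V$ above depends on $S$. Weighted families can be merged at little cost, so one kernel test can compete with any countable list of procedures, at each alternative separately.

**Theorem 6.** *Let $\Phi_1,\Phi_2,\dots$ be arbitrary level $\alpha$ goodness-of-fit tests, where $\Phi_l$ uses $n_l$ observations. There is a single weighted family $\mathcal V$ with the following property. If $\Phi_l$ rejects with probability at least $1-\beta$ at some $f\in\mathcal F$, then so does $\Phi^{\rm GOF}_{\mathcal V}$, as soon as*
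$$
n\ge C(\varepsilon,\alpha,\beta,b,B)\,n_l^{1+\varepsilon}\log(l+1).
$$

The same merging gives homogeneity and independence tests that adapt to any sequence of sets $S_l$, at the cost of a factor of order $\log(l+1)$.

## 6 Detection in Gaussian Noise

Theorem 3 follows from a statement about Gaussian mixtures. A *prior* will mean a finitely supported distribution $\pi$ of a vector $\theta\in\mathbb R^N$. Let $Z\sim N(0,I_N)$ be independent of $\theta$, and write
$$
D_s(\pi)={\rm KL}\big(\text{law of }\sqrt s\,\theta+Z\ \big\|\ \text{law of }Z\big).
$$

**Theorem 7.** *For every $\varepsilon\in(0,1)$ there is $R_0(\varepsilon)$ such that the following holds for all $R\ge R_0$ and all $N$. Suppose that $\|\theta\|\le R$ under $\pi$, and that*
$$
\pi\big\{\|\Pi_V\theta\|^2\ge R^{-\varepsilon}\psi(V,t)\big\}\le e^{-t} \tag{4}
$$
*for all subspaces $V$ and all integers $t\ge1$. Then $D_1(\pi)\le R^{-\varepsilon/4}$.*

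The hypothesis concerns quadratic forms only, while the conclusion excludes every test. Duality turns it into a covering theorem.

**Theorem 8.** *(i) Let $S$ lie in the ball of radius $R\ge2$ in $\mathbb R^N$, and suppose that $D_1(\pi)\ge\gamma>0$ for every prior on $S$. Then $w(S)\le C(\varepsilon,\gamma)R^\varepsilon$ for every $\varepsilon>0$.*

*(ii) There is a sequence of sets $S$, with radii $R\to\infty$, such that $\theta=0$ can be tested against $\theta\in S$ from $\theta+Z$ with errors tending to zero, while $w(S)\ge c\log R/\log\log R$.*

Part (ii) also shows that $w(S)/n^*(S)$ is unbounded in the density problem. Indeed, the sets in its proof are finite, so we may embed $n^{-1/2}S$ in $\mathcal F$ through bounded, centered, orthonormal functions on $[0,1]$ and apply the central limit theorem.

To prove Theorem 7, we first write $\pi$ as a mixture of priors that satisfy a Poincaré inequality, at an information cost controlled by $D_s(\pi)$ itself. Next we show that, for each of these priors, the divergence at a slightly lower signal strength is controlled by the mean and covariance. This is where effects of higher order are excluded. Condition (4) then bounds the means and covariances by a small multiple of the information cost, and the resulting recursion forces $D_1(\pi)$ to be small.

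## 7 Concluding Remarks

For bounded alternatives, maximizing a studentized MMD over a suitable family of kernels always attains the minimax exponent. That exponent is determined by the inner products among the departures, through the testing width.

Three limitations remain. First, the loss in Theorem 8 lies between $\log R/\log\log R$ and $R^{o(1)}$, and we do not know whether it is polylogarithmic. For special classes, the results cited in Section 1 are sharper. Second, the family of kernels depends on $S$ and may be exponentially large, and we make no claim about computation. Third, our lower bounds for homogeneity and independence concern alternatives described by their departures. They do not cover models in which the nuisance distribution reveals information about $f$.

## 8 Proofs

For vectors, matrices and tensors, $\|\cdot\|$ is the Euclidean (Hilbert–Schmidt) norm and $\|\cdot\|_{\rm op}$ is the operator norm. For a random tensor, $\|U\|_q=(\mathbb E\|U\|^q)^{1/q}$, and its variance is the sum of the variances of its entries. Constants $C$, and the meaning of "$R$ large", may depend on fixed exponents and polynomial degrees. They never depend on the dimension or on the prior.

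We use two standard facts. First, for any random vector $U$ with finite moments, the map $g\mapsto\mathbb Eg(\cdot+U)$ is a bijection of the polynomials of degree at most $J$, because it preserves leading terms. Second, if $G=\mathbb Eg(\cdot+\sigma Z)$ and $H=\mathbb Eh(\cdot+\sigma Z)$, with $g,h$ of polynomial growth, then the Hermite expansion gives
$$
\mathbb E\,g(x+\sigma Z)h(x+\sigma Z)=\sum_{j\ge0}\frac{\sigma^{2j}}{j!}\langle\nabla^jG(x),\nabla^jH(x)\rangle . \tag{5}
$$
In particular, if $g$ is a polynomial of degree at most $J$, then
$$
\sigma\|\nabla g(x+\sigma Z)\|_2\le\sqrt J\,\|g(x+\sigma Z)\|_2. \tag{6}
$$

**Proof of Theorems 1 and 2.** We allow $Y_i\sim q$ for a general $q$. Suppose that the two samples have the same distribution. Given the first half of the data, the $\xi_i$ with $i>m$ are independent and symmetric. Conditioning on their absolute values and applying Hoeffding's inequality gives $\mathbb P(T_V\ge x)\le e^{-x^2/2}$. The level is therefore at most $\sum_j\alpha e^{-t_j}\le\alpha$.

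Now let $p,q\le B$ and $f=p-q\in S$. Put $L=m/(2w(S;\mathcal V))$. There is $(V,t)\in\mathcal V$ such that $a=\|\Pi_Vf\|^2$ satisfies $ma\ge L\psi(V,t)$. The variable $\langle\hat g_V,f\rangle$ has mean $a$ and variance at most $2Ba/m$, and $\mathbb E\|\hat g_V\|^2\le a+2B\dim V/m$. Given the first half, $\mathbb E\xi_i=\langle\hat g_V,f\rangle$ and $\mathbb E\xi_i^2\le4B\|\hat g_V\|^2$.

Let $v^2=16mB\|\hat g_V\|^2/\beta$. If $L\ge32B/\beta$, then by the inequalities of Markov and Chebyshev each of the following fails with probability at most $\beta/4$:
$$
\langle\hat g_V,f\rangle\ge\frac a2,\qquad
\|\hat g_V\|^2\le\frac4\beta\Big(a+\frac{2B\dim V}m\Big),\qquad
\sum_{i>m}\xi_i^2\le v^2,\qquad
\sum_{i>m}\xi_i\ge m\langle\hat g_V,f\rangle-v .
$$
When all four hold,
$$
\Big(\frac{ma}{2v}\Big)^2\ge\frac{\beta^2(ma)^2}{256B(ma+2B\dim V)}\ge\frac{\beta^2Lt}{512B}.
$$
For large $C_0$ it follows that $T_V\ge ma/(2v)-1\ge\sqrt{2t\log(e/\alpha)}$, so the test rejects. ∎

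**Proof of Theorem 3.** Let $\varphi$ be the test, viewed as a $[0,1]$-valued function of the sample, and let $\eta=1-\alpha-\beta$. We may assume that $\varphi$ is symmetric.

*Reduction to finite dimension.* Choose a finite $\sigma$-algebra $\mathcal G$ such that $\mathbb E_{\mu^n}[\varphi\mid\mathcal G^{\otimes n}]$ is within $\eta B^{-n}/4$ of $\varphi$ in $L_1(\mu^n)$, and replace $\varphi$ by this conditional expectation. Rejection probabilities on $\mathcal F$ change by at most $\eta/4$. They now depend on $f$ only through $\bar f=\mathbb E_\mu[f\mid\mathcal G]\in\mathcal F$.

Let $E\cong\mathbb R^N$ be the space of centered $\mathcal G$-measurable functions. For $V\subset E$ we have $\Pi_Vf=\Pi_V\bar f$. We may therefore assume that $S\subset E$, and that the polynomial
$$
F(f)=\int\varphi\prod_{i=1}^n(1+f(x_i))\,d\mu^n,\qquad f\in E,
$$
satisfies $F(f)-F(0)\ge\eta/2$ on $S$.

*Passage to Gaussian noise.* Let $\tau=n/b$, and let $g$ be the polynomial with $\mathbb Eg(f+Z/\sqrt\tau)=F(f)$. Fix $f\in S\cup\{0\}$ and put $P=(1+f)\mu$. Let $\varphi_j$ be the Hoeffding components of $\varphi$ under $P^n$, so that
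$$
\sum_j\binom nj\|\varphi_j\|^2_{L_2(P^j)}\le1.
$$
For $h\in E$, the function $h/(1+f)$ has $P$-mean zero. Hence $F(f+h)=\sum_j\binom nj\int\varphi_j\,h^{\otimes j}\,d\mu^j$, and
$$
\|\nabla^jF(f)\|^2\le j!^2\binom nj^2b^{-j}\|\varphi_j\|^2_{L_2(P^j)}.
$$
Since $j!\binom nj\le n^j$, identity (5) gives $\mathbb Eg(f+Z/\sqrt\tau)^2\le1$.

Let $q_0$ be the density of $Z/\sqrt\tau$, and $q_1$ that of $f+Z/\sqrt\tau$ with $f$ drawn from a prior on $S$. By Cauchy–Schwarz,
$$
\frac\eta2\le\int g\,(q_1-q_0)\le2\Big(\int(\sqrt{q_1}-\sqrt{q_0})^2\Big)^{1/2}\le2\,{\rm KL}(q_1\|q_0)^{1/2}.
$$
As $\|f\|^2\le B$ on $\mathcal F$, Theorem 8(i) applies to $\sqrt\tau S$ with $\gamma=\eta^2/16$ and $R=2\sqrt{\tau B}$. Thus $w(S)=\tau\,w(\sqrt\tau S)\le Cn^{1+\varepsilon}$. ∎

**Proof of Theorems 4 and 5.** Both parts (i) are contained in the proof of Theorems 1 and 2. For Theorem 4(ii), restrict to $q=1$ and regard the second sample as randomization. For Theorem 5(ii), note that $p=1$ belongs to the null, and that $p=1+f$ has departure $f$ for every $f\in S$. In both cases we obtain a goodness-of-fit test, and Theorem 3 applies. ∎

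**Proof of Theorem 6.** Let $S_l$ be the set of $f\in\mathcal F$ at which $\Phi_l$ rejects with probability at least $1-\beta$. For each nonempty $S_l$, choose $\mathcal V_l$ with $w(S_l;\mathcal V_l)\le2w(S_l)$. Add $2\log(l+1)$ to every weight in $\mathcal V_l$, and let $\mathcal V$ be the union. This is a weighted family because $\sum_l(l+1)^{-2}\le1$. It satisfies $w(S_l;\mathcal V)\le2(1+2\log(l+1))w(S_l)$. Now apply Theorems 2 and 3. ∎

**Proof of Theorem 7.** Call a prior *stable* if, with $X=\theta+Z$,
$$
{\rm var}\,\mathbb E[g(\theta)\mid X]\le\tfrac12{\rm var}\,g(\theta)\quad\text{for all }g.
$$
Conditional expectations given $X$ and given $\theta$ are adjoint operators. Stability therefore implies ${\rm var}\,\mathbb E[h(X)\mid\theta]\le\frac12{\rm var}\,h(X)$, that is,
$$
{\rm var}\,\mathbb E[h(X)\mid\theta]\le\mathbb E\,{\rm var}(h(X)\mid\theta).
$$
Combining this with the Gaussian Poincaré inequality, and with (5), respectively, we get
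$$
{\rm var}\,h(X)\le2\,\mathbb E\|\nabla h(X)\|^2\quad\text{for smooth }h, \tag{7}
$$
$$
{\rm var}\,F(\theta)\le\sum_{j\ge1}\mathbb E\|\nabla^jF(\theta)\|^2\quad\text{for polynomials }F. \tag{8}
$$
In particular, the covariance of a stable prior has operator norm at most one.

***Step 1: decomposition into stable priors.*** Decompositions at small information cost were developed by Austin (2020) and Eldan (2020). The one below uses the relation between maximal correlation and convex envelopes described by Anantharam et al. (2013).

**Lemma 1.** *Every prior is a finite mixture $\pi=\sum_u\omega_u\rho_u$ of stable priors with $\sum_u\omega_u{\rm KL}(\rho_u\|\pi)\le D_4(\pi)$.*

*Proof.* Let ${\rm Ent}$ be Shannon entropy and put $\Psi=D_1+\frac12{\rm Ent}$. This function is continuous on the simplex of distributions on the support of $\pi$, so the convex hull of its graph is compact. Hence some finite mixture representing $\pi$, with positive weights, maximizes $\sum_u\omega_u\Psi(\rho_u)$.

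Let $\rho$ be a component, and let $g$ have $\rho$-mean zero. Splitting $\rho$ into $(1\pm xg)\rho$ cannot increase the objective. Therefore
$$
0\ge\frac{d^2}{dx^2}\Psi((1+xg)\rho)\Big|_{x=0}=\mathbb E\big(\mathbb E[g\mid X]\big)^2-\tfrac12\mathbb Eg^2,
$$
so $\rho$ is stable.

Let $I=\sum_u\omega_u{\rm KL}(\rho_u\|\pi)$, the mutual information between $\theta$ and the label $u$. Comparison with the trivial mixture gives $\sum_u\omega_uD_1(\rho_u)\ge I/2$. By sufficiency, $D_4$ is the divergence of four observations of $\theta$ with independent standard Gaussian noises. Relative entropy with respect to a product measure is superadditive, so $D_4\ge4D_1$. Finally, $\sum_u\omega_uD_4(\rho_u)-D_4(\pi)$ is the mutual information between $u$ and $2\theta+Z$, which is at most $I$. Thus $2I\le D_4(\pi)+I$. ∎

***Step 2: the divergence of a stable prior.*** We need two lemmas, proved in the appendices. The first says that (8) is nearly inherited by the posterior after a weak observation.

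**Lemma 2.** *Fix $\delta,\zeta\in(0,1)$ and an integer $\ell\ge 1$, and let $R$ be large. Let $\theta$ have a stable prior with $\|\theta\|\le R$, and let $Y=\theta+\sigma Z$ with $\sigma^2\ge R^\delta$. With probability at least $1-R^{-9}$, the conditional distribution of $\theta$ given $Y$ satisfies*
$$
{\rm var}\,F(\theta)\le R^\zeta\sum_{j\ge1}\mathbb E\|\nabla^jF(\theta)\|^2\quad\text{for all polynomials $F$ of degree at most }\ell. \tag{9}
$$

The second says that, under (9), third moments are controlled by second moments.

**Lemma 3.** *For every $\zeta\in(0,1)$ there is an $\ell$ such that the following holds for large $R$. If $\theta$ is centered, satisfies (9), and $\|\theta\|\le2R$, then*
$$
\|\mathbb E\theta^{\otimes3}\|^2\le R^{4\zeta}\|\mathbb E\theta^{\otimes2}\|^2+R^{-2}.
$$

Fix $\delta\in(0,1)$. Let $\rho$ be stable, with $\|\theta\|\le R$, mean $\bar\theta$ and covariance $\Sigma$. We claim that for large $R$,
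$$
D_s(\rho)\le s\|\bar\theta\|^2+s^2\|\Sigma\|^2+R^{-1}\qquad\text{at }s=R^{-\delta}. \tag{10}
$$

To see this, observe $t\theta+B_t$, where $(B_t)$ is a Brownian motion. Let $\bar\theta_t$, $\Sigma_t$ and $\kappa_t$ be the posterior mean, covariance and third central moment. The filtering equations, also known as stochastic localization (Eldan, 2013), read
$$
d\bar\theta_t=\Sigma_t\,d\tilde B_t,\qquad d\Sigma_t=\kappa_t\,d\tilde B_t-\Sigma_t^2\,dt,
$$
where $\tilde B$ is the innovation Brownian motion. All coefficients are bounded. Girsanov's theorem and Itô's formula give
$$
\frac d{dt}D_t(\rho)=\tfrac12\mathbb E\|\bar\theta_t\|^2,\qquad
\frac d{dt}\mathbb E\|\bar\theta_t\|^2=\mathbb E\|\Sigma_t\|^2,\qquad
\frac d{dt}\mathbb E\|\Sigma_t\|^2\le\mathbb E\|\kappa_t\|^2.
$$

For $0<t\le R^{-\delta}$, apply Lemma 2 with $\sigma^2=1/t$ and $\zeta=\delta/4$, and then Lemma 3 to the centered posterior. On the exceptional event, use $\|\kappa_t\|^2\le(2R)^6$. This gives
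$$
\mathbb E\|\kappa_t\|^2\le R^\delta\,\mathbb E\|\Sigma_t\|^2+R^{-1}.
$$
By Grönwall's inequality, $\mathbb E\|\Sigma_t\|^2\le e(\|\Sigma\|^2+R^{-1})$ for $t\le R^{-\delta}$. Integrating twice proves (10).

***Step 3: the recursion.*** Put
$$
a=R^{-\varepsilon},\qquad k=\lceil8/\varepsilon\rceil,\qquad\delta=\frac\varepsilon{16k},\qquad\Lambda=4R^{2\delta}.
$$
For large $R$ we have $\Lambda^k\le R^{\varepsilon/4}$. Fix $1\le s\le\Lambda^{k-1}$. Apply Lemma 1 to the law of $\sqrt{\Lambda s/4}\,\theta$, whose norm is at most $R^2$. Then apply (10), with $R^2$ in place of $R$, to each component. In the original scale we obtain $\pi=\sum_u\omega_u\rho_u$ such that, by convexity of $D_s$,
$$
\sum_u\omega_u{\rm KL}(\rho_u\|\pi)\le D_{\Lambda s}(\pi),\qquad
D_s(\pi)\le\sum_u\omega_u\big(s\|\bar\theta_u\|^2+s^2\|\Sigma_u\|^2\big)+R^{-1}. \tag{11}
$$
Here $\bar\theta_u$ and $\Sigma_u$ are the mean and covariance of $\rho_u$, and $s\|\Sigma_u\|_{\rm op}\le1$.

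Fix a component $\rho$, drop its index, and put $\tau=1+{\rm KL}(\rho\|\pi)$. Given $V$, let $t(\theta)$ be the least integer $t\ge1$ with $\|\Pi_V\theta\|^2<a\psi(V,t)$. By (4),
$$
\mathbb E_\pi e^{t(\theta)/2}\le\sum_{t\ge1}e^{1-t/2}\le e^{3/2}.
$$
The variational formula for relative entropy gives $\mathbb E_\rho t(\theta)\le3\tau$. Since $\psi$ is concave in $t$,
$$
\mathbb E_\rho\|\Pi_V\theta\|^2\le3a\,\psi(V,\tau).
$$

Taking $V$ to be the span of $\bar\theta$ gives $\|\bar\theta\|^2\le6a\tau$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $\Sigma$. Taking $V$ to be the span of the first $i$ eigenvectors gives
$$
\sum_{i\le\tau}\lambda_i\le6a\tau,\qquad\lambda_i\le6a\sqrt{\tau/i}\quad(i>\tau).
$$
Also ${\rm tr}\,\Sigma\le R^2$, so the indices $i>R^4/a^2$ contribute at most $a^2$ to $\sum_i\lambda_i^2$. Using $s\lambda_1\le1$ and $as\le R^{-3\varepsilon/4}$, we find
$$
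s\|\bar\theta\|^2+s^2\|\Sigma\|^2\le12as\tau+Ca^2s^2\tau\log R\le r\tau,\qquad r:=R^{-\varepsilon/2}.
$$

Now (11) becomes $D_s(\pi)\le2r+rD_{\Lambda s}(\pi)$. Iterate this from $s=1$ and use $D_{\Lambda^k}(\pi)\le\Lambda^kR^2/2\le R^3$. For large $R$,
$$
D_1(\pi)\le4r+r^kR^3\le R^{-\varepsilon/4}.\qquad∎
$$

**Proof of Theorem 8.** *Part (i).* We may assume $\varepsilon<1$, and enlarge $R$ so that it is large and $R^{-\varepsilon/4}<\gamma$. Let $\tilde S=R^{\varepsilon/2}S$, which has radius at most $R^2$. Let $S_0\subset\tilde S$ be a finite $1/10$-net.

By Theorem 7, every prior on $S_0$ gives probability more than $e^{-t}$ to the set $\{\|\Pi_V\theta\|^2\ge\psi(V,t)\}$, for some $V$ and some integer $t$. Necessarily $t\le R^4$ and $\dim V\le R^8$. Such pairs induce only finitely many functions $e^t\mathbf 1\{\|\Pi_V\theta\|^2\ge\psi(V,t)\}$ on $S_0$. Von Neumann's minimax theorem therefore gives a finitely supported distribution $\nu$ on pairs such that
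$$
\mathbb E_\nu\,e^t\mathbf 1\{\|\Pi_V\theta\|^2\ge\psi(V,t)\}\ge1\qquad\text{for all }\theta\in S_0.
$$
Put $p_t=e^{-t}R^{-4}$. It follows that $S_0$ is the union, over integers $1\le t\le R^4$, of the sets
$$
S_t=\big\{\theta\in S_0:\ \nu\{V:\|\Pi_V\theta\|^2\ge\psi(V,t)\}\ge p_t\big\}.
$$

We shall sample subspaces from $\nu$, after removing the dependence on $N$. Fix $t$. Let $E$ be the span of the eigenvectors of $\mathbb E_\nu\Pi_V$ with eigenvalue above $p_t/(200R^4)$. Then $\dim E\le200R^{12}/p_t$. For each $\theta\in S_t$, Markov's inequality gives
$$
\nu\{\|\Pi_V(\theta-\Pi_E\theta)\|>1/10\}\le p_t/2.
$$
Let $V'=\Pi_EV$. Then $\dim V'\le\dim V$ and $\|\Pi_{V'}\theta\|\ge\|\Pi_V\Pi_E\theta\|$. Thus, for each $\theta\in S_t$, with $\nu$-probability at least $p_t/2$,
$$
\|\Pi_{V'}\theta\|\ge\psi(V',t)^{1/2}-1/10. \tag{12}
$$

The left side depends only on $\Pi_E\theta$. Choose at most $(21R^2)^{\dim E}$ points of $S_t$ whose projections form a $1/10$-net of $\Pi_ES_t$. Draw
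$$
\big\lceil(2/p_t)(1+\dim E\cdot\log(21R^2))\big\rceil\le e^{2t}R^{21}
$$
independent subspaces from $\nu$. By a union bound, with positive probability every chosen point satisfies (12) for one of them. Fix such a draw for each $t$.

After accounting for both nets, every $\theta\in\tilde S$ satisfies
$$
\|\Pi_{V'}\theta\|\ge\psi(V',t)^{1/2}-3/10\ge\tfrac12\psi(V',t)^{1/2}
$$
for one of the selected pairs. Give each $V'$ selected at level $t$ the weight $t'=3t+21\log R$. This is a weighted family, and $\psi(V',t')\le24\log R\cdot\psi(V',t)$. Hence $w(S)=R^\varepsilon w(\tilde S)\le96R^\varepsilon\log R$. As $\varepsilon$ is arbitrary, (i) follows.

*Part (ii).* Let $k=\sqrt N/\log N$. Let $S'$ consist of the vectors in $\{0,\pm1\}^N$ with between $k/2$ and $2k$ nonzero entries. Put $\tau=24\log\log N$ and $S=\sqrt\tau S'$, so that $\log R\asymp\log N$.

Count the coordinates of the observation that exceed $\sqrt\tau/2$ in absolute value. A zero coordinate is counted with probability at most $2/\log^3N$, and a nonzero one with probability at least $1/2$. For large $N$, each alternative raises the mean count by at least $k/5$. The variance is always at most $2N/\log^3N+2k=o(k^2)$. The count therefore gives a test with vanishing errors.

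Now let $\theta$ have independent coordinates, equal to $1$ and to $-1$ with probability $k/(2N)$ each, and zero otherwise. Then $\mathbb P(\theta\in S')\to1$. The squared sub-Gaussian norm of each coordinate is $O(1/\log N)$, and
$$
\mathbb E\|\Pi_V\theta\|^2=k\dim V/N\le\sqrt{\dim V}/\log N.
$$
For independent centered coordinates with squared sub-Gaussian norm at most $v$, the Hanson–Wright inequality (Rudelson and Vershynin, 2013) says that $\|\Pi_V\theta\|^2$ exceeds its mean by $Cv\,\psi(V,t)$ with probability at most $e^{-t}/2$. By a union bound, for any weighted family there is $\theta\in S'$ with $\|\Pi_{V_j}\theta\|^2\le C\psi(V_j,t_j)/\log N$ for all $j$. Thus $w(S)\ge c\log N/\tau$. ∎

## Appendix A. Proof of Lemma 2

We first prove a conditional Poincaré inequality for test functions that depend polynomially on $Y$. We then show that posterior moments are nearly polynomials in $Y$, so that test functions may be built from them.

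**Step (i).** Let $G(y,\theta)$ be a polynomial of degree at most $J$. We claim that for large $R$,
$$
\mathbb E\,{\rm var}(G(Y,\theta)\mid Y)\le C\sum_{j\ge1}\mathbb E\|\nabla_\theta^jG(Y,\theta)\|^2. \tag{13}
$$
Choose a polynomial $g$ of degree at most $J$ such that $H(y,\theta)=G(y,\theta)-g(y)$ satisfies $\mathbb E_\theta H(\theta+\sigma z,\theta)=0$ for every $z$. This is possible by the first fact in Section 8. Apply (8) to $\theta\mapsto H(\theta+\sigma z,\theta)$ and average over $z=Z$. With all functions evaluated at $(Y,\theta)$,
$$
\|H\|_2^2\le C\sum_{1\le i+j\le J}\|\nabla_y^i\nabla_\theta^jH\|_2^2.
$$
By (6), applied conditionally on $\theta$, each derivative in $y$ costs a factor of at most $\sqrt J/\sigma$. Also $\nabla_\theta^jH=\nabla_\theta^jG$ for $j\ge1$. Hence
$$
\|H\|_2^2\le C\sigma^{-2}\|H\|_2^2+C\sum_{j\ge1}\|\nabla^j_\theta G\|_2^2.
$$
The first term on the right can be absorbed, and $\|H\|_2^2$ bounds the left side of (13). Summing over entries extends (13) to tensor-valued $G$.

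**Step (ii).** Let $M_j=\mathbb E[\theta^{\otimes j}\mid Y]$. We claim that for any fixed $j$, $q\ge2$ and $Q$ there is a degree $J$ such that, for large $R$, some tensor-valued polynomial $\tilde M_j$ of degree at most $J$ satisfies
$$
\|M_j-\tilde M_j(Y)\|_q\le R^{-Q}. \tag{14}
$$

Realize $Y$ as $X+\tilde\sigma Z'$, where $X$ is as in (7), $Z'$ is an independent standard Gaussian vector and $\tilde\sigma^2=\sigma^2-1$. Let $h$ have polynomial growth, with $\|h(Y)\|_2=1$, and suppose that $h(Y)$ is orthogonal to all polynomials in $Y$ of degree at most $J$. Put $H=\mathbb Eh(\cdot+\tilde\sigma Z')$ and $v_i=\tilde\sigma^i\|\nabla^iH(X)\|_2$. By (5), $v_i\le\sqrt{i!}$. By (7),
$$
v_i\le\tilde\sigma^i\|\mathbb E\nabla^iH(X)\|+\sqrt2\,\tilde\sigma^{-1}v_{i+1}.
$$

Fix $i\le J$ and a symmetric tensor $a$ of order $i$ and norm one. Let $G$ be the polynomial with $\mathbb EG(X+x)=\langle a,x^{\otimes i}\rangle/i!$. Then $\nabla^iG=a$, and $\mathbb E\nabla^lG(X)=0$ for $l<i$. Repeated use of (7) gives $\|\nabla^lG(X)\|_2\le2^{i/2}$.

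Write $G=\mathbb Eg(\cdot+\tilde\sigma Z')$ with $g$ a polynomial of degree $i$. Expand the identity $\mathbb Eg(Y)h(Y)=0$ by (5), and maximize over $a$. This gives $\tilde\sigma^i\|\mathbb E\nabla^iH(X)\|\le C\sum_{l<i}\tilde\sigma^{l-i}v_l$. Therefore
$$
v_i\le C\tilde\sigma^{-1}\Big(v_{i+1}+\sum_{l<i}v_l\Big),\qquad 0\le i\le J.
$$

Let $v^*=\max_{i\le J+1}\tilde\sigma^{-i/2}v_i$. For $i\le J$, the last display gives $\tilde\sigma^{-i/2}v_i\le C\tilde\sigma^{-1/2}v^*\le v^*/2$. So the maximum is attained at $i=J+1$, and
$$
\|\mathbb E[h(Y)\mid X]\|_2=v_0\le v^*\le C\tilde\sigma^{-J/2}.
$$

Now let $\tilde M_j(Y)$ be the $L_2$ projection of $M_j$ onto polynomials of degree at most $J$, and let $U=M_j-\tilde M_j(Y)$. Applying the last bound to each entry of $U$, we get
$$
\|U\|_2^2=\mathbb E\langle U,\theta^{\otimes j}\rangle=\mathbb E\langle\mathbb E[U\mid X],\theta^{\otimes j}\rangle\le C\tilde\sigma^{-J/2}R^j\|U\|_2.
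$$

It remains to pass from $L_2$ to $L_q$. By (7) and tensorization, $Y$ satisfies a Poincaré inequality with constant $2\sigma^2$. Apply it to $\|P\|^{q'/2}$, where $P$ is a tensor-valued polynomial and $q'\ge4$ is a power of two. Hölder's inequality yields
$$
\|P(Y)\|_{q'}\le C\big(\|P(Y)\|_{q'/2}+\sigma\|\nabla P(Y)\|_{q'}\big).
$$
Induction on the degree and on $q'$, together with (6), shows that $\|P(Y)\|_{q'}\le C\|P(Y)\|_2$. Consequently $\|U\|_{2q-2}\le CR^j$, and
$$
\|U\|_q^q\le\|U\|_2\|U\|_{2q-2}^{q-1}\le C\tilde\sigma^{-J/2}R^{jq}.
$$
Since $\tilde\sigma^2\ge R^\delta/2$, a large enough $J$ gives (14).

**Step (iii).** We use the Appell tensors of the posterior. Appell tensors and cumulants also appear in recent work on the Kannan–Lovász–Simonovits conjecture (Balasubramanian and Kasiviswanathan, 2026; Bizeul et al., 2026), but we need only their elementary properties. Define symmetric tensors $P_j=P_j(\theta;Y)$ by
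$$
\frac{e^{\langle x,\theta\rangle}}{\mathbb E[e^{\langle x,\theta\rangle}\mid Y]}=\sum_{j\ge0}\frac{\langle P_j,x^{\otimes j}\rangle}{j!}.
$$
Each $P_j$ is a fixed linear combination of symmetrized tensor products of $\theta$ and $M_1,\dots,M_j$. It satisfies $\|P_j\|\le CR^j$, and $\mathbb E[P_j\mid Y]=0$ for $j\ge1$. Every polynomial has the expansion
$$
F(\theta)=\sum_j\frac1{j!}\big\langle\mathbb E[\nabla^jF(\theta)\mid Y],P_j\big\rangle, \tag{15}
$$
as one sees by taking $F=e^{\langle x,\cdot\rangle}$ and comparing coefficients.

Regard $\Gamma_j=\mathbb E[P_j\otimes P_j\mid Y]$ as an operator on $(\mathbb R^N)^{\otimes j}$. Then $\Gamma_0=1$ and ${\rm tr}\,\Gamma_j\le CR^{2j}$. For a tensor $a$, the derivative $\nabla^i_\theta\langle a,P_j\rangle$ is $j!/(j-i)!$ times the contraction of the symmetrization of $a$ with $P_{j-i}$. Hence
$$
\mathbb E\big[\|\nabla^i_\theta\langle a,P_j\rangle\|^2\mid Y\big]\le C\|a\|^2\|\Gamma_{j-i}\|_{\rm op}. \tag{16}
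$$

Fix $1\le j\le\ell$ and an integer $p\ge1$, and let $G=\Gamma_j^pP_j$. Then ${\rm var}(G\mid Y)={\rm tr}\,\Gamma_j^{2p+1}$. The function $G$ and its derivatives in $\theta$ are built from $\theta,M_1,\dots,M_{2j}$ by a bounded number of sums, permutations of indices, tensor products and contractions between distinct factors. These operations are bounded in Hilbert–Schmidt norm, independently of $N$. For the derivatives, this follows from the formula preceding (16).

Replace each $M_i$ by $\tilde M_i(Y)$, with $q$ and $Q$ in (14) large enough. By Hölder's inequality, this changes $G$ and each of its derivatives in $\theta$ by at most one in $L_2$. The result is a polynomial in $(Y,\theta)$ of bounded degree, so (13) applies. Using (16) for each row of $\Gamma_j^p$, we obtain
$$
\mathbb E\,{\rm tr}\,\Gamma_j^{2p+1}\le C+C\,\mathbb E\big[u_{j-1}\,{\rm tr}\,\Gamma_j^{2p}\big],\qquad u_j:=\max_{0\le i\le j}\|\Gamma_i\|_{\rm op}\ge1.
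$$

For $u,\lambda\ge0$ we have $Cu\lambda^{2p}\le\frac12\lambda^{2p+1}+(2Cu)^{2p}\lambda$. Apply this to the eigenvalues of $\Gamma_j$, absorb the first term, and use the bound on ${\rm tr}\,\Gamma_j$. This gives $\mathbb Eu_j^{2p+1}\le CR^{2j}\,\mathbb Eu_{j-1}^{2p+1}$, and so
$$
\mathbb Eu_\ell^{2p+1}\le CR^{2\ell^2}.
$$
The exponent on the right does not depend on $p$. For large enough $p$, Markov's inequality therefore gives $u_\ell\le R^{\zeta/2}$ with probability at least $1-R^{-9}$. On this event, (15) implies (9) for large $R$. ∎

## Appendix B. Proof of Lemma 3

We isolate a block of the third moment on which all relevant spectra are controlled, and then apply matrix concentration. The argument was suggested by lower bounds for two-query locally decodable codes (see, e.g., Kerenidis and de Wolf, 2004).

Write $\kappa=\mathbb E\theta^{\otimes3}$ and $\Sigma=\mathbb E\theta^{\otimes2}$. We may assume $\|\kappa\|^2\ge R^{-2}$. Fix an odd integer $q>50/\zeta$ and take $\ell=2q$. By (9), $\|\Sigma\|_{\rm op}\le R^\zeta$.

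**Step (i): selecting a block.** Let $\Pi_0$ project onto the eigenvectors of $\Sigma$ with eigenvalue at most $R^{-20}$, and let $\theta'$ be an independent copy of $\theta$. Applying $\Pi_0$ to one index of $\kappa$ gives a tensor with squared norm
$$
\mathbb E\langle\Pi_0\theta,\Pi_0\theta'\rangle\langle\theta,\theta'\rangle^2\le16R^4\|\Pi_0\Sigma\|\le32R^{-5}.
$$
These directions can therefore be discarded. The remaining space has dimension at most $4R^{22}$.

Split this space into $O(\log R)$ spectral subspaces of $\Sigma$, each with eigenvalues in an interval $(\lambda/2,\lambda]$ with $\lambda\le R^\zeta$. This splits $\kappa$ into orthogonal blocks. One of them, $A^0$, with levels $\lambda_1,\lambda_2,\lambda_3$, has
$$
h:=\|A^0\|^2\ge\|\kappa\|^2/(C\log^3R).
$$

For $i=1,2,3$, flatten $A^0$ into a matrix whose rows correspond to its $i$th index, and form the Gram matrix of the rows. This Gram matrix has trace $h$. Its eigenvalues below $hR^{-23}$ sum to at most $4h/R$, and we discard the corresponding directions. Split the rest dyadically, again into $O(\log R)$ spectral subspaces.

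We obtain subspaces $V_1,V_2,V_3$, of dimensions $N_i$ and with Gram eigenvalues in $(d_i/2,d_i]$, such that the restriction $A$ of $\kappa$ to $V_1\otimes V_2\otimes V_3$ satisfies
$$
\|A\|^2\ge\frac h{C\log^3R},\qquad\|A\|^2\le N_id_i\le2h,\qquad N_i\lambda_i^2\le4\|\Sigma\|^2. \tag{17}
$$
The $i$th flattening of $A$ has squared operator norm at most $d_i$. The vector $\theta_i=\Pi_{V_i}\theta$ has covariance at most $\lambda_iI$. Relabel so that $d_1\ge d_2\ge d_3$, and put
$$
L=\min_id_i/\lambda_i^2.
$$
By (17), $\|\kappa\|^2\le CL\|\Sigma\|^2\log^6R$. It suffices to prove that $L\le CR^{3\zeta}\log^6R$.

**Step (ii): matrix concentration.** Let $X=\theta_3+Z$, with $Z$ standard Gaussian in $V_3$. By (9), (5) and the Gaussian Poincaré inequality,
$$
{\rm var}\,g(X)\le CR^\zeta\,\mathbb E\|\nabla g(X)\|^2\quad\text{for polynomials $g$ of degree at most }2q. \tag{18}
$$
For a random matrix, write $[F]=(\mathbb E\|F\|_{\rm op}^{2q})^{1/(2q)}$. Let $F$ be a symmetric matrix polynomial of degree at most two and size at most $R^{50}$, and let $\Gamma=\sum_i(\partial_iF)^2$. We claim that
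$$
[F(X)-\mathbb EF(X)]\le R^\zeta\,[\Gamma(X)^{1/2}]. \tag{19}
$$

We follow the symmetrization argument of Huang and Tropp (2021), checking that it needs only (18). Let $G=F(X)-F(X')$, with $X'$ an independent copy of $X$. Since $q$ is odd, $\mathbb EG^q=0$. For real $x,y$,
$$
\Big(\frac{x^q-y^q}{x-y}\Big)^2\le\frac{q^2}2\big(x^{2q-2}+y^{2q-2}\big).
$$
In an eigenbasis of $G$, this gives $\|\partial(G^q)\|^2\le q^2\,{\rm tr}((\partial G)^2G^{2q-2})$ for each partial derivative $\partial$. Apply the Efron–Stein inequality and (18) to the entries of $G^q$:
$$
\mathbb E\,{\rm tr}\,G^{2q}\le CR^\zeta\,\mathbb E\,{\rm tr}\big((\Gamma(X)+\Gamma(X'))G^{2q-2}\big).
$$
Hölder's inequality gives $(\mathbb E\,{\rm tr}\,G^{2q})^{1/q}\le CR^\zeta(\mathbb E\,{\rm tr}\,\Gamma(X)^q)^{1/q}$. Jensen's inequality then gives (19), because $CR^{\zeta/2+25/q}\le R^\zeta$ for large $R$.

For a rectangular linear function $F(x)=\sum_kx_kF_k$, apply (19) to its symmetric dilation. Since $X$ is centered, we get
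$$
[F(X)]^2\le R^{2\zeta}\max\Big\{\Big\|\sum_kF_kF_k^\top\Big\|_{\rm op},\ \Big\|\sum_kF_k^\top F_k\Big\|_{\rm op}\Big\}. \tag{20}
$$

**Step (iii): applying it to the block.** Let $A_1,\dots,A_{N_3}$ be the $N_1\times N_2$ slices of $A$. Then $\sum_iA_iA_i^\top\preceq d_1I$ and $\sum_iA_i^\top A_i\preceq d_2I$. Define
$$
M(x)=\sum_kx_kA_k,\qquad H(x)=\big(A_1M(x)^\top,\dots,A_{N_3}M(x)^\top\big),\qquad W(x)=M(x)M(x)^\top.
$$
By (20), $[M(X)]\le R^\zeta\sqrt{d_1}$.

Write $H(x)=\sum_kx_kH_k$. First,
$$
\sum_kH_kH_k^\top=\sum_{i,k}A_iA_k^\top A_kA_i^\top\preceq d_1d_2I.
$$
Second, the matrices $H_k$, stacked vertically, map an array $(z_{a'i})$ to the array
$$
\sum_{a',b}A_{a'bk}\Big(\sum_iA_{abi}z_{a'i}\Big),\qquad\text{indexed by }(a,k).
$$
The inner and outer sums each apply the third flattening of $A$, or its transpose, tensored with an identity. Each has operator norm at most $\sqrt{d_3}$. Hence $\|\sum_kH_k^\top H_k\|_{\rm op}\le d_3^2\le d_1d_2$, and (20) gives $[H(X)]\le R^\zeta\sqrt{d_1d_2}$.

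Since $\partial_iW=A_iM^\top+MA_i^\top$, and $(U+U^\top)^2\preceq2(UU^\top+U^\top U)$ for any square matrix $U$,
$$
\sum_i(\partial_iW)^2\preceq2HH^\top+2d_2MM^\top.
$$
By (19), $[W(X)-\mathbb EW(X)]\le3R^{2\zeta}\sqrt{d_1d_2}$. As $W$ is quadratic,
$$
W(\theta_3)-\mathbb EW(\theta_3)=\mathbb E[W(X)-\mathbb EW(X)\mid\theta].
$$
Also $\mathbb EW(\theta_3)\preceq\lambda_3d_1I$. Jensen's inequality now gives
$$
[W(\theta_3)]\le\Omega:=\lambda_3d_1+3R^{2\zeta}\sqrt{d_1d_2}.
$$

**Step (iv): conclusion.** By the definition of $A$, we have $\|A\|^2=\mathbb E\,\theta_1^\top M(\theta_3)\theta_2$. The event $\|M(\theta_3)\|_{\rm op}^2>R^\zeta\Omega$ has probability at most $R^{-2q\zeta}\le R^{-100}$. Its contribution to this expectation is at most $8R^{-97}\|A\|\le\|A\|^2/2$. On its complement, use Cauchy–Schwarz and (17):
$$
\|A\|^2\le2\big(R^\zeta\Omega\,\lambda_1N_1\lambda_2N_2\big)^{1/2}\le4h\Big(\frac{R^\zeta\Omega\lambda_1\lambda_2}{d_1d_2}\Big)^{1/2}.
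$$
Since $\lambda_i\le\sqrt{d_i/L}$, $d_3\le d_2$ and $\lambda_1\le R^\zeta$,
$$
\frac{\Omega\lambda_1\lambda_2}{d_1d_2}=\frac{\lambda_1\lambda_2\lambda_3}{d_2}+\frac{3R^{2\zeta}\lambda_1\lambda_2}{\sqrt{d_1d_2}}\le\frac{4R^{2\zeta}}L.
$$
Comparison with the lower bound on $\|A\|^2$ in (17) gives $L\le CR^{3\zeta}\log^6R$, as required. ∎
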